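\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\sign}{sign}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Turaev's realization problem]{On leading terms of Alexander polynomials\\ and Turaev's realization problem}
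\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a Laurent polynomial is the Alexander polynomial, or the Seiberg-Witten invariant, of a closed oriented $3$-manifold. Turaev's realization problem for torsions therefore has no effective solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of the main results}
Let $M$ be a closed connected oriented $3$-manifold with first Betti number $n>0$, and identify $H_1(M;\ZZ)/{\rm tors}$ with $G:=\ZZ^n$. The Alexander polynomial $\Delta_M\in\ZZ[G]$ is the order of the module $H_1(M;\ZZ[G])$. It is well defined up to multiplication by $\pm G$. For $n\ge2$ it coincides with the Milnor torsion of $M$ and, by the theorem of Meng and Taubes \cite{MT}, with a generating function for the Seiberg-Witten invariants of $M$.

Turaev's realization problem asks for a characterization of the torsions, and in particular of the Alexander polynomials, that arise from closed $3$-manifolds (see the open problems in \cite{Tbook} and \cite{Tsurvey}). For knots the answer is Seifert's classical theorem \cite{Seifert}. For closed manifolds, Alcaraz \cite{Alcaraz} has characterized the polynomials that occur when $n=1$ and proved realization results when $n\le3$. The surgery method of Levine \cite{Levine} allows one to multiply $\Delta_M$ by any symmetric polynomial of augmentation $1$.

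For larger $n$ there is a further restriction. Turaev showed that $\Delta_M$ lies in the $(n-3)$-rd power of the augmentation ideal, with a leading term that is determined by the triple cup product. By Sullivan \cite{Sullivan} every alternating trilinear form is such a cup product. As far as we know, however, the realization problem has remained open for every $n\ge4$.

We show that in general it has no effective solution.

\begin{theorem}\label{thm:intro}
There is a non-recursive set $\cS$ of natural numbers with the following property. For every sufficiently large odd $n$ there is a computable sequence $(\Delta_a)_{a\ge0}$ in $\ZZ[\ZZ^n]$ such that:
\begin{itemize}
\item[(a)] if $a\in\cS$, then $\Delta_a$ is the Alexander polynomial of a closed oriented $3$-manifold with first homology group $\ZZ^n$;
\item[(b)] if $a\notin\cS$, then $\Delta_a$ is not the Alexander polynomial of any closed oriented $3$-manifold with first Betti number $n$, whatever the torsion in its homology.
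\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:intro}
Let $n$ be odd and sufficiently large, and consider closed oriented $3$-manifolds with first homology group $\ZZ^n$.

It is undecidable whether an element of $\ZZ[\ZZ^n]$ is a Reidemeister-Turaev torsion of such a manifold, and whether a finitely supported function $\ZZ^n\to\ZZ$ is the Seiberg-Witten function of such a manifold.

Further, no computable function of a realizable polynomial bounds the number of tetrahedra that are needed to realize it.
\end{corollary}

We do not make the lower bound on $n$ explicit, and our results leave open the cases in which $n$ is small or even.

The proof compares two ways in which $\Delta_M$ constrains the cup product form $\mu_M\in\bigwedge^3G$. The leading term of $\Delta_M$ imposes polynomial equations on $\mu_M$. The zeros of $\Delta_M$ on the torus of unitary characters impose linear equations, because they must carry the index of Lusztig's family of signature operators (Proposition \ref{prop:zeros}). Together these conditions can encode any Diophantine equation.

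The main work is the converse. Given a solution, which may be arbitrarily large, we must construct a manifold whose Alexander polynomial was written down before the solution was known. This is made possible by Theorem \ref{thm:main}, which is proved in three steps in \S\ref{sec:proof}. We first compute the effect of inserting $3$-tori into $\#^n(S^1\times S^2)$. This operation is a form of the Borromean surgery of Matveev \cite{Matveev}, and we control it by crossing changes as in \cite{Levine}. We next use algebraic $L$-theory to construct hermitian forms of unbounded signature and fixed discriminant. The count of Chern numbers in this step is modelled on the argument of Nielsen and Ninomiya \cite{NN}. Finally, a theorem of Wall on unimodular lattices allows us to split off these forms from a part that determines the leading term.

\subsection{General notation}
All manifolds are oriented. For $G=\ZZ^n$, with multiplicative basis $(t_i)$, we set $\Lambda:=\ZZ[G]$, write $I$ for the augmentation ideal and write $x$ for the row vector with entries $x_i:=t_i-1$. We identify $I^j/I^{j+1}$ with the group of forms of degree $j$ in the classes $y_i$ of the $x_i$. The bar denotes the involution $g\mapsto g^{-1}$ of $\Lambda$. We set $|f|^2:=f\bar f$ and write $A^*$ for the conjugate transpose of a matrix $A$. Equality up to $\pm G$ is written $\doteq$.

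We set $\TT:=\Hom(G,S^1)$, so that $H^*(\TT;\ZZ)=\bigwedge^*G$, and write $Z(f)\subset\TT$ for the zero set of $f\in\Lambda$. A subscript $3$, as in $\Lambda_3$ or $\TT_3$, refers to the group $\ZZ^3$. For an injective homomorphism $\gamma:\ZZ^3\to G$ we set
\[
w_\gamma:=\gamma(t_1)\wedge\gamma(t_2)\wedge\gamma(t_3)\in{\bigwedge}^3G .
\]

The order of a finitely generated torsion $\Lambda$-module is the element of $\Lambda/{\pm G}$ defined by its lengths at the primes of height one. A module that is not torsion has order $0$. The signature of a unimodular lattice $\Gamma$ is denoted by $\sigma(\Gamma)$.

\section{Review of the Alexander polynomial}

In this section $M$ is a closed connected $3$-manifold with $H_1(M;\ZZ)/{\rm tors}=G$ and $n\ge3$. We write $\mu_M\in\bigwedge^3G$ for its triple cup product form.

\subsection{The leading term}
To $\mu=(\mu_{ijl})\in\bigwedge^3G$ one attaches the alternating matrix $(\sum_l\mu_{ijl}y_l)_{i,j}$. For $\mu=\mu_M$ it represents, up to sign, the Bockstein map $H_2(M;\QQ)\to H_1(M;\QQ)\otimes I/I^2$. The minor obtained by deleting the $i$-th row and column is $y_i^2\Det(\mu)$, where $\Det(\mu)$ is a form of degree $n-3$ that does not depend on $i$.

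\begin{theorem}[{Turaev \cite[Chap.~III]{Tbook}}]\label{thm:turaev}
One has $\Delta_M\in I^{n-3}$ and
\[
\Delta_M\equiv\pm\,\#H_1(M;\ZZ)_{\rm tors}\cdot\Det(\mu_M)\pmod{I^{n-2}}.
\]
\end{theorem}

\subsection{Zeros on the unit torus}

\begin{proposition}\label{prop:zeros}
Let $E$ be a finite set of injective homomorphisms $\ZZ^3\to G$, let $X\subset\TT_3$ be finite, and let $\TT_0\subset\TT$ be a subtorus of codimension at least $4$. Then the set
\[
Y:=\TT_0\cup\bigcup_{\gamma\in E}\{\chi\in\TT:\chi\circ\gamma\in X\}
\]
has an open neighbourhood $U$ with the following property: for every $M$ with $Z(\Delta_M)\subset U$ one has $\mu_M\in\sum_{\gamma\in E}\QQ w_\gamma$.
\end{proposition}

\begin{proof}
Set $Z:=Z(\Delta_M)\cup\{1\}$ and let $\chi\notin Z$. Since $\chi\ne1$, the groups $H_0(M;\CC_\chi)$ and $H_3(M;\CC_\chi)$ vanish. Over the local ring of $\CC[G]$ at $\chi$ the chain complex of $M$ is therefore equivalent to a square matrix placed in degrees two and one. Its determinant is $\Delta_M$ up to a unit, and hence is a unit. Thus $H_*(M;\CC_\chi)=0$.

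Following Lusztig \cite{Lusztig}, consider the odd signature operators of $M$ twisted by the characters $\chi\in\TT$. They form a family of self-adjoint elliptic operators, with an index in $K^1(\TT)$. By the index theorem for such families \cite[\S3]{APS}, its Chern character is a non-zero constant times the integral over $M$ of the Chern character of the Poincar\'e line bundle on $M\times\TT$. That integral is $\pm\mu_M\in H^3(\TT;\QQ)$. By Hodge theory the operators are invertible outside $Z$. Hence $\mu_M$ restricts to zero in $H^3(\TT\setminus Z;\QQ)$.

Let $U$ be an open regular neighbourhood of the polyhedron $Y$. If $Z\subset U$, then $\mu_M$ comes from $H^3_c(U;\QQ)\simeq H_{n-3}(Y;\QQ)$. Its Poincar\'e dual is thus represented by a simplicial cycle in which each simplex lies in a fibre of one of the maps $\chi\mapsto\chi\circ\gamma$. If an invariant differential form $\alpha\in\bigwedge^{n-3}G\otimes\QQ$ satisfies $\alpha\wedge w_\gamma=0$ for all $\gamma\in E$, then it vanishes on all of these fibres, and so $\alpha\wedge\mu_M=0$. The claim follows by duality.
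\end{proof}

\section{Review of hermitian forms over $\Lambda$}

\subsection{Forms on relation modules}
We write $P^\vee$ for the module of conjugate-linear maps $P\to\Lambda$. A \emph{form} on a finitely generated reflexive module $P$ is a homomorphism $L:P\to P^\vee$. It has an adjoint $L^*$, and is hermitian if $L=L^*$. Its discriminant $\disc(L)$ is the order of $\coker(L)$. Reflexive modules are free at primes of height one, so discriminants obey the usual rules for determinants of block matrices.

A homomorphism is \emph{negligible} if it factors through a finitely generated free module. We write $L\sim L'$ if $L-L'$ is negligible.

Assume that $n\ge3$ and set $K:=\ker(x:\Lambda^n\to\Lambda)$. The Koszul complex shows that $K$ is generated by the vectors $\kappa_{ij}:=x_ie_j-x_je_i$ and that $K^\vee=\Lambda^n/\Lambda x^*$. In particular, every functional on $K$ extends to $\Lambda^n$ and takes values in $I$. The forms on $K^\vee$ constitute the module
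\[
\cM:=\{\Psi\in M_n(\Lambda):x\Psi=0,\ \Psi x^*=0\},
\]
and the negligible ones are the sums of matrices $\kappa\kappa'^*$ with $\kappa,\kappa'\in K$. The minor of $\Psi\in\cM$ obtained by deleting the $i$-th row and column is $|x_i|^2\disc(\Psi)$, up to a unit.

For $\Psi\in\cM$ one has $\Psi_{ij}\equiv\sum_l\mu_{ijl}x_l\pmod{I^2}$ for a unique alternating tensor $\mu$. We denote it by $[\Psi]\in\bigwedge^3G$. For $n=3$ the basic example is
\begin{equation}\label{eq:Theta}
\Theta:=\begin{pmatrix}0&t_2x_3&-t_3x_2\\-t_1x_3&0&t_3x_1\\t_1x_2&-t_2x_1&0\end{pmatrix},
\qquad \Theta^*=(t_1t_2t_3)^{-1}\Theta .
\end{equation}
It is an isomorphism $K_3^\vee\to K_3$, and $[\Theta]=t_1\wedge t_2\wedge t_3$. We set $J:=\Theta^{-1}$, a form on $K_3$.

\begin{lemma}\label{lem:class}
An element $\Psi$ of $\cM$ is negligible if and only if $[\Psi]=0$. In particular, the forms on $K_3$ modulo negligible forms constitute an infinite cyclic group generated by $J$, and $J^*\sim J$.
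\end{lemma}

\begin{proof}
The quotient of $\cM$ by the negligible forms is the first Koszul homology group of $K$, that is, $\Tor_1^\Lambda(\ZZ,K)\simeq\Tor_3^\Lambda(\ZZ,\ZZ)\simeq\bigwedge^3G$. The map $\Psi\mapsto[\Psi]$ factors through this quotient. It is surjective, as one sees by placing $\Theta$ in any three coordinates. It is therefore injective on the quotient.
\end{proof}

For each injective $\gamma:\ZZ^3\to G$ we set $K_\gamma:=K_3\otimes_{\Lambda_3,\gamma}\Lambda\subset\Lambda^3$, and keep the letters $J$ and $\Theta$ for the induced maps. We also fix words in the $t_i$ that represent $\gamma(t_1),\gamma(t_2),\gamma(t_3)$. Their Fox derivatives define a map $\iota_\gamma:K_\gamma\to K$, and
\begin{equation}\label{eq:push}
[\iota_\gamma\Theta\iota_\gamma^\vee]=w_\gamma .
\end{equation}

\begin{lemma}\label{lem:extend}
A negligible hermitian form on $K_{\gamma_1}\oplus\dots\oplus K_{\gamma_s}\oplus\Lambda^r$ is the restriction of a hermitian form on $\Lambda^{3s+r}$.
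\end{lemma}

\begin{proof}
Each block of the form extends to the free modules, because functionals do. We choose the extensions of opposite off-diagonal blocks to be adjoint. It remains to treat a single $K_\gamma$. In this proof we write $x$ for the regular sequence $(\gamma(t_i)-1)_{i\le3}$.

Rows $a,b$ satisfy $x^*a+b^*x=0$ if and only if $a=cx$ and $b=-\bar cx$ for some $c\in\Lambda$. The module $M_3(\Lambda)/\{x^*a+b^*x\}$ thus has projective dimension at most two. It is locally free at primes of height at most two, and is therefore torsion-free. Hence the matrices that restrict to the zero form on $K_\gamma$ are exactly the $x^*a+b^*x$.

Suppose that $B$ restricts to a hermitian form. Then $B-B^*=x^*a+b^*x$. Adding the adjoint gives $a+b=cx$ with $c+\bar c=0$. Since $G$ is torsion-free, we may write $\bar c=f-\bar f$. The matrix $B-x^*a-fx^*x$ is then hermitian and has the same restriction as $B$.
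\end{proof}

\begin{definition}
Let $\Gamma$ be an even unimodular lattice. A \emph{$\Gamma$-form} is a hermitian form $\theta$ on $(K_3\otimes\Gamma)\oplus\Lambda_3^r$, for some $r\ge0$, whose restriction to $K_3\otimes\Gamma$ is $\sim J\otimes\Gamma$. We write $\theta(1)$ for the augmentation of its restriction to $\Lambda_3^r$.
\end{definition}

\begin{lemma}\label{lem:origin}
For a $\Gamma$-form $\theta$ one has $\disc(\theta)(1)=\pm\det\theta(1)$.
\end{lemma}

\begin{proof}
Invert the set $1+I$. A negligible endomorphism of $K_3\otimes\Gamma$ has image in $I(K_3\otimes\Gamma)$. By Nakayama's lemma the restriction of $\theta$ to $K_3\otimes\Gamma$ therefore becomes invertible. Its Schur complement is congruent to $\theta(1)$ modulo $I$, because functionals on $K_3$ take values in $I$.
\end{proof}

\subsection{Linking forms}
By a \emph{linking form} we mean a finitely generated torsion $\Lambda_3$-module of projective dimension at most one, with a non-singular hermitian pairing into ${\rm Frac}(\Lambda_3)/\Lambda_3$. If $\theta$ is a hermitian form of non-zero discriminant, then $\partial\theta$ denotes $\coker(\theta)$ with the pairing induced by $\theta^{-1}$.

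We need the following standard facts from algebraic surgery.

\begin{proposition}[Ranicki, Shaneson]\label{prop:L}
There is an additive invariant $\cQ\mapsto[\cQ]$ of linking forms, with values in $L_3(\Lambda_3)\simeq\ZZ\oplus(\ZZ/2)^3$, that changes sign with the pairing. If $[\cQ]=0$, then $E_8\otimes\cQ\simeq\partial\eta$ for a hermitian form $\eta$ on a free module.
\end{proposition}

\begin{proof}
A linking form is resolved by a $1$-dimensional $(-1)$-symmetric Poincar\'e complex \cite[\S3.4]{Rexact}. The product of this complex with the quadratic form $E_8$ is a $(-1)$-quadratic Poincar\'e complex \cite[\S8]{Rats}. We let $[\cQ]$ be its cobordism class. A null-cobordant $1$-dimensional quadratic complex is homotopy equivalent to the boundary of a quadratic form \cite[\S5]{Rats}, and $\eta$ is the symmetrization of that form. Finitely generated projective $\Lambda_3$-modules are stably free, and the group $L_3(\Lambda_3)=\bigoplus_iL_{3-i}(\ZZ)^{\binom3i}$ is given by \cite{Shaneson}.
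\end{proof}

\section{The main result}

\subsection{Statement of the main result}
Let $X\subset\TT_3$ be the set of the $64$ points $(1,\zeta,\zeta')$ in which $\zeta$ and $\zeta'$ are primitive fifteenth roots of unity.

\begin{theorem}\label{thm:main}
There is an absolute constant $m_0\in\ZZ_{>0}$ such that, for every neighbourhood $O$ of $X$, there exists $\Pi\in\Lambda_3$ with $\Pi(1)=1$, $Z(\Pi)\subset O$ and the following property.

Let $E$ be a finite set of injective homomorphisms $\ZZ^3\to G$, where $n\ge3$, and let $\Psi\in\cM$ satisfy $[\Psi]\in m_0\sum_{\gamma\in E}\ZZ w_\gamma$. Then there is a closed $3$-manifold $M$ with $H_1(M;\ZZ)=G$ and
\[
\Delta_M\doteq\disc\bigl(4(\Psi+\Psi^*)\bigr)\cdot\prod_{\gamma\in E}\gamma(\Pi).
\]
\end{theorem}

The essential point is that the last factor does not depend on $\Psi$. The proof is given in \S\ref{sec:proof}. We first explain how the result implies Theorem \ref{thm:intro}.

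\subsection{A Diophantine lemma}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there are a non-recursive set $\cS$ and a finite system of integral polynomial equations of degree at most two, in unknowns $\eta_1,\eta_2,\dots$, such that $a\in\cS$ if and only if the system has an integer solution with $\eta_1=a$. We fix such data.

\begin{lemma}\label{lem:dioph}
Let $C\ge2$. For every sufficiently large $k$ there are a partition $\{2,\dots,k\}=\cH\sqcup\cP$, groups $V_h,V_h'$ $(h\in\cH)$ of integral linear forms in the variables $y_p$ $(p\in\cP)$, and a computable sequence of integral quadratic forms $q_a$ in these variables, with the following properties.
\begin{itemize}
\item[(i)] If $a\in\cS$, then $q_a=\sum_h\ell_h\ell_h'$ with $\ell_h\in V_h$ and $\ell_h'\in V_h'$.
\item[(ii)] If $q_a=\sum_h\ell_h\ell_h'/D_h$ for integral forms $\ell_h\in\QQ V_h$, $\ell_h'\in\QQ V_h'$ and integers $0<|D_h|\le C^k$, then $a\in\cS$.
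\end{itemize}
\end{lemma}

\begin{proof}
Put $j:=\lfloor k^{1/5}\rfloor$. Enlarge the system by unknowns and equations for the first $j$ iterated squares of each original unknown. Let $\eta_1,\dots,\eta_m$ be the resulting unknowns and put $\eta_0:=1$. Replace each monomial $\eta_i\eta_l$ by $u_iv_l$, and add the equations
\[
u_0v_0=1,\qquad u_iv_0=u_0v_i\quad(1\le i\le m),\qquad u_1v_0=a .
\]
This gives $O(j)$ equations $\sum_iu_ib_{\alpha i}(v)=c_\alpha$, with integral linear forms $b_{\alpha i}$ that do not depend on $a$. A solution $\eta$ gives the solution $u=v=\eta$. Conversely, a solution $(u,v)$ gives the solution $\eta_i=u_iv_0$.

Take variables $y_{\alpha i}$ and $y'_{\alpha i}$, and put
\[
q_a:=\sum_\alpha c_\alpha y_{\alpha0}y'_{\alpha0},\qquad
\ell(u):=\sum_{\alpha,i}u_iy_{\alpha i},\qquad
\ell'(v):=\sum_{\alpha,i}b_{\alpha i}(v)y'_{\alpha i}.
\]
Let ${\rm tr}_\alpha$ denote the sum over $i$ of the coefficients of $y_{\alpha i}y'_{\alpha i}$. The equations say that all ${\rm tr}_\alpha$ vanish on $q_a-\ell(u)\ell'(v)$. The group of integral bilinear forms in $y,y'$ on which all ${\rm tr}_\alpha$ vanish is generated by the products
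\[
y_{\alpha i}\cdot y'_{\beta l}\quad((\alpha,i)\ne(\beta,l)),\qquad
(y_{\alpha0}+y_{\alpha i})\cdot(y'_{\alpha0}-y'_{\alpha i})\quad(i\ne0).
\]
For each such product we take an index $h$, and let $V_h$ and $V'_h$ be generated by its two factors. We take one further index $h_0$, with $V_{h_0}:=\ell(\ZZ^{m+1})$ and $V'_{h_0}:=\ell'(\ZZ^{m+1})$. This uses $O(j^4)=o(k)$ indices and variables, and we add unused variables to reach the total $k-1$. Claim (i) is now clear.

In case (ii) write $\ell_{h_0}=\ell(u)$ and $\ell'_{h_0}=\ell'(v)$. The $u_i$ and $v_0$ occur as coefficients of these forms, so they are integers. Applying the maps ${\rm tr}_\alpha$ shows that $\eta_i:=u_iv_0/D_{h_0}$ solves the enlarged system with $\eta_1=a$. If an original unknown has denominator $b$, then $b^{2^j}\le C^k$. For large $k$ this forces $b=1$.
\end{proof}

\subsection{The deduction of Theorem \ref{thm:intro}}
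Let $n=2k+1$ be large and apply Lemma \ref{lem:dioph} with $C=8m_0$. Write $G=G'\oplus G''$, where $G'$ has basis $t_0,\dots,t_k$ and $G''$ has basis $z_1,\dots,z_k$. We identify $G'$ with the group of integral linear forms in $y_0,\dots,y_k$.

Let $W\subset\bigwedge^3G$ be the group of elements $\mu=\sum_{j=1}^k\beta_j\wedge z_j$ with
\begin{equation}\label{eq:beta}
\begin{aligned}
\beta_1&=d_1\,t_0\wedge t_1+\textstyle\sum_{h\in\cH}\ell_h\wedge t_h,\\
\beta_h&=d_h\,t_0\wedge t_h+\ell'_h\wedge t_1&&(h\in\cH),\\
\beta_p&=d_p\,t_0\wedge t_p&&(p\in\cP),
\end{aligned}
\end{equation}
where $d_j\in\ZZ$, $\ell_h\in V_h$ and $\ell'_h\in V'_h$. It is generated by decomposable elements, so $W=\sum_{\gamma\in E}\ZZ w_\gamma$ for a finite set $E$.

For $\beta=\sum_{i<l}\beta^{il}t_i\wedge t_l$ put $\beta(y):=\sum_{i<l}\beta^{il}(y_ie_l-y_le_i)$. This column is annihilated by the row $y=(y_0,\dots,y_k)$. There is thus a polynomial $\delta_\mu$ such that
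\begin{equation}\label{eq:delta}
\det\bigl(w,\beta_1(y),\dots,\beta_k(y)\bigr)=\delta_\mu(y)\cdot yw
\end{equation}
for every column $w$. The $G''\times G''$ block of the alternating matrix of $\mu$ is zero, and so $\Det(\mu)=\pm\delta_\mu^2$. Take $w=e_0$ and expand first along the columns indexed by $\cP$. The coefficient of $y_0^{k-1}$ in $\delta_\mu$ is $d_1\cdots d_k$, and when it is non-zero one obtains
\begin{equation}\label{eq:formula}
\delta_\mu(y)=d_1\cdots d_k\cdot y_0^{k-3}\Bigl(y_0^2-\sum_{h\in\cH}\frac{\ell_h\ell'_h}{d_1d_h}\Bigr).
\end{equation}
These formulas also hold for $\mu\in\QQ W$.

\smallskip
\emph{The polynomials.} Let $\TT_0$ be the torus of characters that are trivial on $G'$, and let $U$ be given by Proposition \ref{prop:zeros}. Choose $\Pi$ as in Theorem \ref{thm:main}, with $O$ so small that $Z(\gamma(\Pi))\subset U$ for all $\gamma\in E$. Put
\[
\rho':=\sum_{i=1}^k|x_i|^2,\qquad\rho:=|x_0|^2+\rho',\qquad\omega_j:=1+z_j+\rho ,
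\]
and choose $N_0\in\ZZ_{>0}$ such that $\{\rho\le3/N_0\}\subset U$. None of these choices depends on $a$. Let $\|q_a\|$ be the sum of the absolute values of the coefficients of $q_a$, and set
\[
N:=N_0(1+\|q_a\|),\qquad\varphi:=(x_0-N\rho',x_1,\dots,x_k),\qquad\delta_a:=y_0^{k-3}(y_0^2-q_a).
\]
We define the computable sequence
\[
\Delta_a:=\bigl|(4m_0)^k\,\omega_1\cdots\omega_k\,\delta_a(\varphi)\bigr|^2\cdot\prod_{\gamma\in E}\gamma(\Pi).
\]

We claim that $Z(\Delta_a)\subset U$. On $\TT$ one has ${\rm Re}\,\omega_j\ge\rho$ and ${\rm Re}\,\varphi_0=-\frac12|x_0|^2-N\rho'$, so $\omega_j$ and $\varphi_0$ have no zeros outside $\TT_0$. At a point where $\varphi_0^2=q_a(\varphi)$ one has
\[
\tfrac12|x_0|^2+N\rho'\le(\|q_a\|\rho')^{1/2}.
\]
This gives $\rho'\le\|q_a\|/N^2$ and $|x_0|^2\le2\|q_a\|/N$, whence $\rho\le3/N_0$. The claim follows.

\smallskip
\emph{Proof of (b).} Suppose that $\Delta_M\doteq\Delta_a$. By Proposition \ref{prop:zeros}, $\mu_M$ is an integral element of $\QQ W$. It therefore has the shape (\ref{eq:beta}), with integers $d_j$ and integral forms $\ell_h\in\QQ V_h$ and $\ell'_h\in\QQ V'_h$. Theorem \ref{thm:turaev} gives
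\[
\#H_1(M;\ZZ)_{\rm tors}\cdot\delta_{\mu_M}^2=(8m_0)^{2k}\delta_a^2 .
\]
Thus $\delta_{\mu_M}=\lambda\delta_a$ with $0<|\lambda|\le(8m_0)^k$. By (\ref{eq:formula}) one has $\lambda=d_1\cdots d_k$ and $q_a=\sum_h\ell_h\ell'_h/(d_1d_h)$. Lemma \ref{lem:dioph}(ii) shows that $a\in\cS$.

\smallskip
\emph{Proof of (a).} Let $a\in\cS$. Take all $d_j=1$, and take $\ell_h,\ell'_h$ from Lemma \ref{lem:dioph}(i). The resulting $\mu\in W$ satisfies $\delta_\mu=\delta_a$.

Let $I':=(x_0,\dots,x_k)$, and let $K'\subset K$ consist of the vectors supported on the coordinates $0,\dots,k$. Write $\varphi=(x_0,\dots,x_k)B$, where $B$ is the identity matrix with its initial column replaced by $(1,-N\bar x_1,\dots,-N\bar x_k)^{\rm t}$. Then
\[
r_j:=m_0\,\omega_j\,B\beta_j(\varphi)
\]
lies in $K'$. The $\kappa_{il}$ with $0\le i<l\le k$ generate $K'$ and have independent linear parts. Comparing linear parts therefore gives
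\begin{equation}\label{eq:cong}
r_j\equiv m_0(1+z_j)\sum_{i<l}\beta_j^{il}\kappa_{il}\pmod{I'K'}.
\end{equation}

Let $\Theta_{ilj}\in\cM$ be the matrix $\Theta$ placed in the coordinates $t_i,t_l,z_j$. By (\ref{eq:Theta}), the column of $\Theta_{ilj}+\Theta_{ilj}^*$ indexed by $z_j$ is $(z_j+t_i^{-1}t_l^{-1})\kappa_{il}$. Similarly, for $\kappa\in K'$ and $\kappa':=x_ie_{z_j}-(z_j-1)e_i$, the column of $\kappa\kappa'^*+\kappa'\kappa^*$ indexed by $z_j$ is $\bar x_i\kappa$. In both cases the other columns indexed by the basis of $G''$ vanish.

By (\ref{eq:cong}) we can thus add a negligible form to $m_0\sum\beta_j^{il}\Theta_{ilj}$ to obtain $\Psi\in\cM$ with $[\Psi]=m_0\mu$ and
\[
\Psi+\Psi^*=\begin{pmatrix}*&R\\R^*&0\end{pmatrix},\qquad R:=(r_1,\dots,r_k).
\]
Since $\det B=1$, the identity (\ref{eq:delta}) gives $\det(e_0,R)=x_0\,m_0^k\,\omega_1\cdots\omega_k\,\delta_a(\varphi)$. Deleting the row and column indexed by $t_0$, we find that
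\[
\disc\bigl(4(\Psi+\Psi^*)\bigr)\doteq\bigl|(4m_0)^k\,\omega_1\cdots\omega_k\,\delta_a(\varphi)\bigr|^2 .
\]
Theorem \ref{thm:main} now provides $M$ with $H_1(M;\ZZ)=G$ and $\Delta_M\doteq\Delta_a$. \qed

\section{The proof of Theorem \ref{thm:main} and the deduction of Corollary \ref{cor:intro}}\label{sec:proof}

\subsection{Surgery with $3$-tori}
Let $D_n$ be a disc with $n$ holes, regarded as a disc with $n$ bands, and identify $H_1(D_n;\ZZ)$ with $G$. Then $H_1(D_n;\Lambda)=K$.

For disjoint $1$-cycles $c,c'$ in the $G$-cover of $D_n\times(0,1)$, let ${\rm lk}(c,c')\in\Lambda$ be the equivariant intersection number of $c'$ with the vertical $2$-chain that joins $c$ to the level $0$. Then
\[
{\rm lk}(c,c')-\overline{{\rm lk}(c',c)}=\Phi(c,c'),
\]
where $\Phi$ is the skew-hermitian intersection form of $D_n$ on $K$, with a suitable sign. The form $\Phi$ can be computed on the cellular chains of two transverse copies of a spine, so it is negligible.

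Now let $\gamma_1,\dots,\gamma_s:\ZZ^3\to G$ be injective homomorphisms, not necessarily distinct, and let $\epsilon_1,\dots,\epsilon_s$ be signs. Put
\[
P:=K_{\gamma_1}\oplus\dots\oplus K_{\gamma_s}\oplus\Lambda^r,
\]
and let $\xi:P\to K$ be a map that restricts to $\iota_{\gamma_v}$ on $K_{\gamma_v}$. We call a form $L$ on $P$ \emph{admissible} if
\[
L\sim\epsilon_1J\oplus\dots\oplus\epsilon_sJ\oplus0\qquad\text{and}\qquad L-L^*=\xi^\vee\Phi\xi .
\]
We write $L(1)$ for the augmentation of its restriction to $\Lambda^r$.

\begin{proposition}\label{prop:surgery}
Admissible forms exist. If $\xi$ is surjective and $L$ is admissible with $\det L(1)=\pm1$, then there is a closed $3$-manifold $M$ with $H_1(M;\ZZ)=G$ and
\[
\Delta_M\doteq\disc\begin{pmatrix}0&\xi\\\xi^\vee&L\end{pmatrix},
\]
where the matrix is regarded as a form on $K^\vee\oplus P$.
\end{proposition}

\begin{proof}
\emph{Construction of an admissible form.} Embed in $D_n\times(0,1)$ a disjoint union $\Sigma$ of $s$ copies of $D_3$ and $r$ annuli, each joined to a base point by a path. Let the bands of the $v$-th copy follow the words chosen for $\gamma_v$. Let the annuli follow null-homologous loops that represent the images under $\xi$ of the basis of $\Lambda^r$. Then $H_1(\Sigma;\Lambda)=P$, and the inclusion induces $\xi$.

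Consider the Seifert form $S(c,c'):={\rm lk}(c^+,c')$, where $c^+$ is the positive push-off. It is defined on all cellular chains of a spine of $\Sigma$, so it is negligible. Moreover $S-S^*=\xi^\vee\Phi\xi+\Phi_\Sigma$, where $\Phi_\Sigma$ is the suitably signed intersection form of $\Sigma$.

Next embed $D_3\times[-1,1]$ in the torus $T^3=\RR^3/\ZZ^3$ as a regular neighbourhood $A$ of the standard $1$-skeleton. Let $A'$ be the complementary handlebody. Equivariant linking in $\RR^3$ defines a Seifert form $S_T$ on $K_3$. It is the composite
\[
K_3=H_1(D_3;\Lambda_3)\longrightarrow H_1(A';\Lambda_3)\xrightarrow{\ \sim\ }K_3^\vee
\]
of the push-off and Alexander duality. The first map is induced by a map of graphs over $\ZZ^3$. It is thus a comparison map between two second syzygies of $\ZZ$, and so is invertible modulo negligible maps. Lemma \ref{lem:class} gives $S_T\sim\pm J$.

We identify $A$ with a product neighbourhood of the $v$-th component of $\Sigma$, and orient $T^3$ so that the identification reverses orientation. Then $S_T-S_T^*$ cancels the corresponding block of $\Phi_\Sigma$. Reversing both the interval $[-1,1]$ and the orientation of $T^3$ replaces $S_T$ by $-S_T^*\sim-S_T$. We may therefore arrange that the $v$-th torus has Seifert form $S_{T,v}\sim\epsilon_vJ$. The form $L_0:=S+\bigoplus_vS_{T,v}$ is then admissible.

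\smallskip
\emph{Adjustment of the embedding.} If $L$ is any admissible form, then $L-L_0$ is negligible and hermitian. By Lemma \ref{lem:extend} it is the restriction of a hermitian matrix indexed by the bands and annuli. Pass the $i$-th band through the $j$-th along an arc of class $g\in G$, where $i=j$ is allowed. This changes $S$ by $\pm(gE_{ij}+g^{-1}E_{ji})$, with $E_{ij}$ the matrix units, and either sign can be obtained. A full twist in the $i$-th band changes $S$ by $\pm E_{ii}$. These moves preserve $\xi$, and the displayed matrices generate the group of hermitian matrices. So we may assume that $L_0=L$.

\smallskip
\emph{The manifold.} Regard $D_n\times(0,1)$ as part of the boundary $\#^n(S^1\times S^2)$ of $D_n\times[0,1]^2$. Attach $2$-handles along the annuli, with the framings that they define. Attach $s$ copies of $T^3\times[0,1]$ along $A\times\{1\}$ by the identifications above. The resulting $4$-manifold $V$ carries a $G$-cover. Its boundary consists of $s$ copies of $T^3$ and a connected manifold $M$.

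The maps from $H_1(\partial A;\ZZ)$ onto $H_1(A;\ZZ)$ and $H_1(A';\ZZ)$ have the same kernel, since both targets map isomorphically to $H_1(T^3;\ZZ)$. Replacing $A$ by $A'$ therefore does not change integral first homology. Hence $H_1(M;\ZZ)=G\oplus\coker L(1)=G$.

As $\gamma_v$ is injective, the cover of the $v$-th torus is a disjoint union of copies of $\RR^3$. The Mayer-Vietoris sequence gives $H_2(V;\Lambda)=\ker\xi$. An element of $\ker\xi$ is represented by a cycle on $\Sigma$, capped off on one side in $D_n\times[0,1]^2$ and on the other in the attached pieces. Intersection numbers of the caps are the linking numbers of their boundaries. The intersection form of $V$ is thus $\lambda=\pm L|_{\ker\xi}$.

Let $R$ be the semilocalization of $\Lambda$ at a prime of height one and its conjugate. It is a principal ideal domain over which the $3$-tori are acyclic. One has $H_0(V;R)=0$ and $H_1(V;R)=\coker(\xi)\otimes R=0$. Duality therefore gives $H_2(V,M;R)\simeq H_2(V;R)^\vee$, and the sequence of the pair $(V,M)$ gives $H_1(M;R)\simeq\coker(\lambda)\otimes R$. Hence $\Delta_M\doteq\disc(\lambda)$. Finally, $\xi$ splits over $R$, and expansion of the block determinant shows that $\disc(\lambda)$ is the discriminant in the statement.
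\end{proof}

\subsection{A line bundle on a hypersurface}

\begin{lemma}\label{lem:bundle}
For every neighbourhood $O$ of $X$ there is a symmetric $\Pi_0\in\Lambda_3$ with $\Pi_0(1)=1$ and the following properties.
\begin{itemize}
\item[(i)] $Z(\Pi_0)$ consists of $64$ smooth spheres $\Sigma_p$ $(p\in X)$ that bound disjoint balls in $O$. The function $\Pi_0$ vanishes on them to first order and is positive outside the balls.
\item[(ii)] There is an invertible $\Lambda_3/\Pi_0$-module $\cL$, with a non-singular hermitian form, that has the same degree $\pm1$ on each $\Sigma_p$, oriented as the boundary of its ball.
\end{itemize}
\end{lemma}

\begin{proof}
With $s=t+t^{-1}$, the symmetrized fifteenth cyclotomic polynomial is
\[
c(t)=1+s(1-s)(4-s^2)=b+\bar b-1,\qquad b:=t^4-t^3+t .
\]
The first expression shows that $c(1)=1$ and that $c<2$ on the unit circle. Put
\[
f:=t_1-1+c(t_2),\qquad g:=c(t_3).
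\]
The common zeros of $f$ and $g$ on $\TT_3$ are exactly the points of $X$. Write $t_i=e^{\sqrt{-1}\vartheta_i}$. At these points the Jacobian of $({\rm Im}f,{\rm Re}f,g)$ is $\frac{dc}{d\vartheta}(\vartheta_2)\frac{dc}{d\vartheta}(\vartheta_3)$.

For $\vartheta=2\pi l/15$ with $l=1,2,4,7$, both $dc/ds$ and $\cos3\vartheta$ have the signs $+,-,+,-$. Put $\alpha(t):=(t-t^{-1})(t^3+t^{-3})$ and $h_0:=\alpha(t_2)\alpha(t_3)$. Then $h_0$ is symmetric, and its product with the Jacobian has the same sign at all points of $X$.

The element $\alpha$ is a unit of $\ZZ[\zeta_{15}]$, and $(\ZZ[\zeta_{15}]\otimes\ZZ[\zeta_{15}])/2$ is a product of fields with $16$ elements. Hence $h_0^{15}\equiv1+2w$ modulo $(c(t_2),c(t_3))$ for some $w$. Replacing $w$ by $b(t_2)w+\overline{b(t_2)w}$, we may assume that $w$ is symmetric. Set
\[
h:=1+(2-c(t_2))w+mg,
\]
with $m\in\ZZ$ chosen so that $h(1)=-1$. On $X$ one has $h=h_0^{15}$. Modulo a maximal ideal that contains $f$, $\bar f$ and $g$, one has $(1-c(t_2))^2=1$. So $c(t_2)$ is $0$ or $2$, and $h$ is $h_0^{15}$ or $1$. It follows that $f,\bar f,g,h$ generate the unit ideal.

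Let $\varrho:=\sum_{i\le3}|x_i|^2$ and $\nu:=1+Th^2\varrho$, for a large integer $T$. Put $q:=g^2+|f|^2$ and
\[
H:=\begin{pmatrix}h+\nu g&\nu f\\\nu\bar f&-\nu g\end{pmatrix},\qquad
\Pi_0:=-\det H=\nu(hg+\nu q).
\]
Then $\Pi_0(1)=1$. Since $\nu\equiv1\pmod h$, the entries of $H$ generate the unit ideal. Thus $\cL:=\coker H$ is an invertible $\Lambda_3/\Pi_0$-module, and the adjugate of $H$ defines a non-singular hermitian form on it.

On a fixed neighbourhood of $1\in\TT_3$ one has $hg+\nu q\ge hg+q>0$. Outside fixed neighbourhoods of $1$ and $X$, the functions $\varrho$ and $q$ are bounded away from zero. There the inequalities $\nu\ge1$ and $\nu\ge2|h|\sqrt{T\varrho}$ give $\Pi_0>0$ for large $T$. Near $p\in X$ the zeros satisfy $\sqrt q\le|h|/\nu=O(1/T)$. In the coordinates $(f',g'):=(Tf,Tg)$ their equation converges smoothly, as $T\to\infty$, to
\[
h(p)g'+h(p)^2\varrho(p)(g'^2+|f'|^2)=0,
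\]
which defines a round sphere. This proves (i).

On $\Sigma_p$, the kernel of $H$ is the eigenline of the traceless matrix $H-h/2$ for the eigenvalue $-h/2$. After normalization, the coordinates $(\nu\,{\rm Im}f,\nu\,{\rm Re}f,\nu g+h/2)$ of this matrix map $\Sigma_p$ to $S^2$, with degree equal to the sign of the Jacobian. The two eigenlines over $S^2$ have degrees $1$ and $-1$. Up to a sign independent of $p$, the degree of $\cL$ is therefore $\sign h(p)$ times the sign of the Jacobian. This proves (ii).
\end{proof}

\subsection{Forms of large signature and fixed discriminant}

\begin{proposition}\label{prop:fixed}
There is an absolute constant $m_0\in\ZZ_{>0}$ such that, for every neighbourhood $O$ of $X$, there exists $\Pi\in\Lambda_3$ with $\Pi(1)=1$, $Z(\Pi)\subset O$ and the following property. For each $m\in m_0\ZZ$ there are an even unimodular lattice $\Gamma$ with $\sigma(\Gamma)=8m$ and a $\Gamma$-form of discriminant $\Pi$.
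\end{proposition}

\begin{proof}
Take $\Pi_0$ and $\cL$ from Lemma \ref{lem:bundle}. For $j\in\ZZ$ let $\cQ_j$ be the module $\cL^{\otimes2j}$, with its induced hermitian form divided by $\Pi_0$. This is a linking form of order $\Pi_0$. Because the exponent is even, the hermitian form is positive definite at the points of $Z(\Pi_0)$.

\smallskip
\emph{Step 1.} Let $a\ge0$, and let $\theta$ be a $\Gamma$-form with $\partial\theta\simeq E_8\otimes\cQ_j^{\oplus a}$. We claim that
\begin{equation}\label{eq:chern}
\sigma(\Gamma)=\pm512\,aj .
\end{equation}

The form $\theta$ defines a hermitian form on a complex vector bundle over $\TT_3\setminus\{1\}$, and this form is non-degenerate off the spheres $\Sigma_p$. Over each component of the non-degenerate locus choose a maximal negative subbundle $\mathcal{E}^-$.

Near $\Sigma_p$ the form is the orthogonal sum of a non-degenerate form and $\Pi_0$ times a definite form. The definite summand has rank $8a$ and degree $\pm16aj$. Neither its sign nor its degree depends on $p$. Just inside $\Sigma_p$ the bundle $\mathcal{E}^-$ has degree zero, because it extends over the ball. Just outside it therefore has degree $\pm16aj$, with the same sign for all $p$.

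Now consider a sphere of small radius $\varepsilon$ around $1$. As $\varepsilon\to0$, the bundle defined by $K_3$ converges to $TS^2\otimes\CC$. The form $\varepsilon J$ converges, up to sign, to $\sqrt{-1}$ times rotation by a right angle, whose two eigenlines have degrees $2$ and $-2$. Negligible forms remain bounded, and $\theta(1)$ is invertible by Lemma \ref{lem:origin}. After the summand $K_3\otimes\Gamma$ is rescaled by $\sqrt\varepsilon$, the form $\theta$ thus converges to a non-degenerate block diagonal form. It follows that $\mathcal{E}^-$ has degree $\pm2\sigma(\Gamma)$ on this sphere.

This sphere and the $64$ outer spheres together bound a region over which $\mathcal{E}^-$ is defined. Hence $2\sigma(\Gamma)=\pm64\cdot16aj$, which is (\ref{eq:chern}).

\smallskip
\emph{Step 2.} Write the Gram matrix of $E_8$ as $B+B^{\rm t}$ with $B$ integral. Then
\[
\theta_0:=J\otimes B+J^*\otimes B^{\rm t}=J\otimes(B+t_1t_2t_3B^{\rm t})
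\]
is an $E_8$-form. Its cokernel is killed by $d:=\det(B+t_1t_2t_3B^{\rm t})$, and $d(1)=1$. So $K_3$ is locally free on the support of the cokernel, and $\partial\theta_0$ is a linking form.

Suppose that a linking form $\cQ$ satisfies $[\cQ]=e[\partial\theta_0]$ with $e\in\ZZ$. We claim that there is a $\Gamma$-form $\theta'$ with $\sigma(\Gamma)=64e$ and $\partial\theta'\simeq E_8\otimes\cQ$.

Let $\theta$ be the sum of $|e|$ copies of $\sign(e)E_8\otimes\theta_0$. It is a $\Gamma$-form on $P=K_3\otimes\Gamma$, where $\sigma(\Gamma)=64e$. By Proposition \ref{prop:L} there is a hermitian form $\eta$ on a free module $F$ with $\partial\eta\simeq(E_8\otimes\cQ)\oplus(-\partial\theta)$. Let $P'\subset P^\vee\oplus F^\vee$ be the inverse image of the diagonal of $\partial\theta\oplus(-\partial\theta)$. Then $\theta\oplus\eta$ extends to a $\Lambda_3$-valued hermitian form $\theta'$ on $P'$, with $\partial\theta'\simeq E_8\otimes\cQ$. There is an exact sequence
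\[
0\to F\to P'\to P^\vee\to0 .
\]
It splits after pull-back along $\theta:P\to P^\vee$, so its class is killed by $d$. The class is also killed by $I$, since $\Ext^1(K_3^\vee,\Lambda_3)\simeq\ZZ$. Hence the sequence splits. Identify $P^\vee$ with $P$ by means of $J\otimes\Gamma$. The inclusion $P\to P'\simeq P\oplus F$ then differs from the standard one by a negligible map. Thus $\theta'$ is a $\Gamma$-form, as claimed.

\smallskip
\emph{Step 3.} Apply Step 2 with $\cQ=0$ and Step 1 with $a=0$. This shows that $[\partial\theta_0]$ has infinite order. It therefore generates a subgroup of $L_3(\Lambda_3)$ of some finite index $a$, which is an absolute constant. Step 2 now applies to $\cQ_j^{\oplus a}$ for every $j$. It yields a $\Gamma$-form of discriminant $\Pi:=\Pi_0^{8a}$, with $\sigma(\Gamma)=\pm512aj$ by Step 1. Negating the form reverses the signature. We can thus take $m_0:=64a$.
\end{proof}

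\subsection{Completion of the proof of Theorem \ref{thm:main}}
We use the following theorem of Wall \cite{Wall}. If the rank of a unimodular lattice exceeds the absolute value of its signature by at least four, then its isometry group is transitive on the primitive characteristic vectors of any given square.

Take $m_0$ and $\Pi$ from Proposition \ref{prop:fixed}. By Lemma \ref{lem:class} and (\ref{eq:push}) we can write
\[
-\Psi=\sum_{\gamma\in E}m_\gamma\,\iota_\gamma\Theta\iota_\gamma^\vee+\sum_i\kappa_i\kappa_i'^*
\]
with $m_\gamma\in m_0\ZZ$ and $\kappa_i,\kappa'_i\in K$. For each $\gamma$ choose a $\Gamma_\gamma$-form $\theta_\gamma$ of discriminant $\Pi$ with $\sigma(\Gamma_\gamma)=8m_\gamma$.

We define a module $P_0$, a hermitian form $H_0$ on it and a map $\xi_0:P_0\to K$ as the direct sum of the following data:
\begin{itemize}
\item[(1)] for each $\gamma$, the module $K_\gamma^2$ with the form $\left(\begin{smallmatrix}0&J\\J^*&0\end{smallmatrix}\right)$ and the map $(2\iota_\gamma,2m_\gamma\iota_\gamma)$;
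\item[(2)] for each $i$, the module $\Lambda^2$ with the form $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and the map $(2\kappa_i,2\kappa'_i)$;
\item[(3)] for each $\gamma$, the form induced from $\theta_\gamma$ by $\gamma$, with the zero map.
\end{itemize}
The forms in (1) and (2) are invertible. Taking their Schur complement gives
\begin{equation}\label{eq:schur}
\disc\begin{pmatrix}0&\xi_0\\\xi_0^\vee&H_0\end{pmatrix}
\doteq\disc\bigl(4(\Psi+\Psi^*)\bigr)\cdot\prod_{\gamma\in E}\gamma(\Pi).
\end{equation}
Since $\xi_0$ is divisible by $2$, we can define $L_0:=H_0+\xi_0^\vee\Phi(\xi_0/2)$. Then $L_0\sim H_0$ and $L_0-L_0^*=\xi_0^\vee\Phi\xi_0$. A column operation shows that (\ref{eq:schur}) remains true with $L_0$ in place of $H_0$.

We now enlarge $(P_0,L_0,\xi_0)$ to $(P,L,\xi)$ by adding pairs of summands $Q\oplus Q'$, with $\xi(Q)=0$, of two kinds.
\begin{itemize}
\item[(4)] For each $\gamma$ take $Q=Q'=K_\gamma$, with $\xi|_{Q'}=\iota_\gamma$ and the form $\left(\begin{smallmatrix}0&J\\J^*&L'\end{smallmatrix}\right)$. Here $L'\sim J$ and $L'-L'^*=\iota_\gamma^\vee\Phi\iota_\gamma$.
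\item[(5)] For each element $\kappa$ of a finite generating set of $K$ take $Q=Q'=\Lambda$, with $\xi|_{Q'}=\kappa$ and the form $\left(\begin{smallmatrix}0&1\\1&L'\end{smallmatrix}\right)$. Here $L'-L'^*=\Phi(\kappa,\kappa)$.
\end{itemize}
The forms $L'$ exist by the first assertion of Proposition \ref{prop:surgery}. Order $P_0$ and the summands $Q'$ in any way. Between two distinct ones, let the block of $L$ be that of $\xi^\vee\Phi\xi$ above the diagonal and zero below it. All other new blocks are zero.

Then $\xi$ is surjective and $L-L^*=\xi^\vee\Phi\xi$. Each $Q$ pairs only with its own $Q'$, and does so by an isomorphism. Expansion along the rows and columns of the $Q$ therefore removes all of the new summands, so the discriminant in Proposition \ref{prop:surgery} is still given by (\ref{eq:schur}). The same expansion gives $\det L(1)=\pm\prod_\gamma\det\theta_\gamma(1)$, because $\Phi$ takes values in $I$. This is $\pm1$ by Lemma \ref{lem:origin}.

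It remains to bring $(P,L,\xi)$ into the shape required by Proposition \ref{prop:surgery}. The copies of $K_\gamma$ in (1), (3) and (4) together form $K_\gamma\otimes\Gamma'_\gamma$, where
\[
\Gamma'_\gamma:=\begin{pmatrix}0&1\\1&0\end{pmatrix}\oplus\Gamma_\gamma\oplus\begin{pmatrix}0&1\\1&1\end{pmatrix}.
\]
One has $L\sim\bigoplus_\gamma(J\otimes\Gamma'_\gamma)\oplus0$. On this summand $\xi$ is given by $\xi(c\otimes u)=(u\cdot v_\gamma)\iota_\gamma(c)$, with
\[
v_\gamma:=(2m_\gamma,2)\oplus0\oplus(1,0).
\]
The vector $v_\gamma$ is primitive and characteristic, and $v_\gamma^2=8m_\gamma=\sigma(\Gamma'_\gamma)$.

The lattice $\Gamma'_\gamma$ is odd and indefinite, so it has an orthogonal basis $(u_l)$ with $u_l^2=\epsilon_l=\pm1$. The vector $\sum_l\epsilon_lu_l$ is also primitive and characteristic of square $\sigma(\Gamma'_\gamma)$. By Wall's theorem we may choose the basis so that this vector is $v_\gamma$. Then $\xi$ restricts to $\iota_\gamma$ on each $K_\gamma\otimes u_l$, and $L$ is admissible for the signs $\epsilon_l$. Proposition \ref{prop:surgery} now gives the required manifold. \qed

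\subsection{The deduction of Corollary \ref{cor:intro}}
Let $H_1(M;\ZZ)=\ZZ^n$ with $n\ge2$. As the Euler structure and the homology orientation vary, the Reidemeister-Turaev torsion of $M$ runs through the elements $\pm g\Delta_M$ (see \cite[Chap.~II]{Tbook}). By \cite{MT}, the same is true of the generating function $\sum_g{\rm SW}(\mathfrak{s}+g)\,g$ as the ${\rm Spin}^c$ structure $\mathfrak{s}$ and the homology orientation vary. An algorithm for either realization problem, applied to the $\Delta_a$, would therefore decide membership of $\cS$.

Finally, one can list the closed oriented triangulated $3$-manifolds with at most a given number of tetrahedra, and compute their homology groups and Alexander polynomials. One can also decide whether two polynomials agree up to $\pm G$ and ${\rm GL}_n(\ZZ)$, by testing each bijection between their supports with integral linear algebra. A computable bound for the number of tetrahedra would thus again make $\cS$ recursive. \qed

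\begin{thebibliography}{99}

\bibitem{Alcaraz} K. Alcaraz,
\newblock The Alexander polynomial for closed 3-manifolds,
\newblock preprint, 2014.

\bibitem{APS} M. F. Atiyah, V. K. Patodi, I. M. Singer,
\newblock Spectral asymmetry and Riemannian geometry III,
\newblock Math. Proc. Cambridge Philos. Soc. {\bf 79} (1976) 71-99.

\bibitem{Levine} J. Levine,
\newblock A method for generating link polynomials,
\newblock Amer. J. Math. {\bf 89} (1967) 69-84.

\bibitem{Lusztig} G. Lusztig,
\newblock Novikov's higher signature and families of elliptic operators,
\newblock J. Differential Geom. {\bf 7} (1972) 229-256.

\bibitem{Mat} Yu. V. Matiyasevich,
\newblock Hilbert's Tenth Problem,
\newblock MIT Press, 1993.

\bibitem{Matveev} S. V. Matveev,
\newblock Generalized surgery of three-dimensional manifolds and representations of homology spheres,
\newblock Math. Notes {\bf 42} (1987) 651-656.

\bibitem{MT} G. Meng, C. H. Taubes,
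\newblock $\underline{\rm SW}$ = Milnor torsion,
\newblock Math. Res. Lett. {\bf 3} (1996) 661-674.

\bibitem{NN} H. B. Nielsen, M. Ninomiya,
\newblock Absence of neutrinos on a lattice I: Proof by homotopy theory,
\newblock Nuclear Phys. B {\bf 185} (1981) 20-40.

\bibitem{Rats} A. Ranicki,
\newblock The algebraic theory of surgery I. Foundations,
\newblock Proc. London Math. Soc. (3) {\bf 40} (1980) 87-192.

\bibitem{Rexact} A. Ranicki,
\newblock Exact Sequences in the Algebraic Theory of Surgery,
\newblock Mathematical Notes {\bf 26}, Princeton Univ. Press, 1981.

\bibitem{Seifert} H. Seifert,
\newblock \"Uber das Geschlecht von Knoten,
\newblock Math. Ann. {\bf 110} (1935) 571-592.

\bibitem{Shaneson} J. L. Shaneson,
\newblock Wall's surgery obstruction groups for $G\times\ZZ$,
\newblock Ann. of Math. (2) {\bf 90} (1969) 296-334.

\bibitem{Sullivan} D. Sullivan,
\newblock On the intersection ring of compact three manifolds,
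\newblock Topology {\bf 14} (1975) 275-277.

\bibitem{Tbook} V. Turaev,
\newblock Torsions of 3-dimensional Manifolds,
\newblock Progress in Mathematics {\bf 208}, Birkh\"auser, 2002.

\bibitem{Tsurvey} V. Turaev,
\newblock Torsions of 3-manifolds,
\newblock Geom. Topol. Monogr. {\bf 4} (2002) 295-302.

\bibitem{Wall} C. T. C. Wall,
\newblock On the orthogonal groups of unimodular quadratic forms,
\newblock Math. Ann. {\bf 147} (1962) 328-338.

\end{thebibliography}
\end{document}
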